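\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{\sc Theorem}
\newtheorem{defi}{\sc Definition}[section]
\newtheorem{lema}[defi]{\sc Lemma}
\newtheorem{prop}[defi]{\sc Proposition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Infinitely Many Sinks of Arbitrary Cyclicity Are Rare Near a Quadratic Homoclinic Tangency.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in a real analytic one-parameter family of surface diffeomorphisms that unfolds generically the quadratic tangencies of a sufficiently dissipative horseshoe, sinks accumulate on the horseshoe and its tangency orbits only for a set of parameters of Hausdorff dimension at most $1/2+\delta$, hence of zero Lebesgue measure. The number $\delta$ tends to zero as the dissipation grows. The horseshoe may be arbitrarily thick, and no bound is imposed on the number of times that each sink passes near the tangencies.
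\end{abstract}

\section{Introduction and statement of the main results.}

Let $M$ be a real analytic surface and let $\{f_t\}$ be a real analytic family of diffeomorphisms of $M$, with $t$ in an open interval that contains $0$. Suppose that $f_0$ has a horseshoe $\Lambda$, that is, a transitive, locally maximal, totally disconnected hyperbolic set with a splitting $E^s\oplus E^u$ into lines. We write $p_t$ for the continuation of a point $p\in\Lambda$.

\begin{defi}\label{dis}\em
The horseshoe is {\em $d$-dissipative} if there is $n\ge1$ such that
$$|\det Df_0^n(z)|\;\|Df_0^n|E^u_z\|^{d}<1\qquad\mbox{for all } z\in\Lambda .$$
\end{defi}

The case $d=0$ is ordinary dissipativity. The case $d=1$ corresponds to the condition $\lambda\sigma^2<1$ used in \cite{cce}.

\begin{defi}\label{tan}\em
A compact set $Q\subset M\setminus\Lambda$ is a {\em set of generic tangencies} of $\Lambda$ if it contains at most one point of each orbit, $f_0^j(Q)$ tends uniformly to $\Lambda$ as $|j|\to\infty$, and each $q\in Q$ has the following property. Take $p,p'\in\Lambda$ with $q\in W^s(p)\cap W^u(p')$. In suitable coordinates, the continuations in $W^s(p_t)$ and $W^u(p'_t)$ of the two arcs through $q$ are graphs $y=s(x,t)$ and $y=u(x,t)$, and at $q$, for $t=0$,
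$$\partial_x(s-u)=0,\qquad \partial_x^2(s-u)\ne0,\qquad \partial_t(s-u)\neq0 .$$
\end{defi}

\begin{defi}\label{loc}\em
Let $U\supset\Lambda$ and $V\supset Q$ be open sets with disjoint closures, and let $m$ be such that $f_0^j(Q)\subset U$ for $|j|\ge m$. An orbit of $f_t$ is {\em localized} if each of its points lies in $U$, or in $f_t^j(V)$ for some $|j|<m$. Its points in $V$ are its {\em visits}, and the times between consecutive visits are its {\em return times}. The {\em cyclicity} of a periodic orbit is its number of visits in one period.
\end{defi}

For a thick horseshoe the tangencies persist on intervals of parameters. Newhouse and Robinson showed that a residual subset of such an interval has infinitely many sinks (\cite{n74}, \cite{n79}, \cite{r}). These sinks are localized, have cyclicity one, and their return times tend to infinity. Catsigeras, Cerminara and Enrich \cite{cce} studied their simultaneous continuation, and pointed out that the prevalence of infinitely many sinks remained open.

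Our main result treats all localized orbits with long return times, whatever their cyclicity.

\begin{teo}\label{t1}
Let $0<\delta\le 1/10$ and $d=(400/\delta)^2$. Let $\Lambda$ be a $d$-dissipative horseshoe of $f_0$ and let $Q$ be a set of generic tangencies of $\Lambda$. There exist $U,V,m$ as in Definition \ref{loc}, and an open interval $I\ni0$, with the following properties.

Let $E_N$ be the set of $t\in I$ for which $f_t$ has a localized periodic orbit that is not a saddle and whose return times are all at least $N$. Then:

(a) $E_N$ can be covered by intervals $J_{N,i}$ such that $\sum_i|J_{N,i}|^{1/2+\delta}\to0$ as $N\to\infty$.

(b) The set $E=\bigcap_N E_N$ has Hausdorff dimension at most $1/2+\delta$. In particular, for Lebesgue almost every $t\in I$ there is $N(t)$ such that every localized periodic orbit with all return times at least $N(t)$ is a saddle.
\end{teo}

The cyclicity of these orbits may be proportional to their period. We prove Theorem \ref{t1} in Sections 2 to 7.

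The next result deals with all the horseshoes of a family at once. We apply Definitions \ref{dis} and \ref{tan} at any parameter $t$. We say that {\em sinks accumulate on $(\Lambda,Q)$} if every neighborhood of the compact set $\Lambda\cup\bigcup_{j\in\mathbb Z}f_t^j(Q)$ contains the whole orbit of a sink.

\begin{teo}\label{t2}
{\em (A)} Let $\delta$ and $d$ be as in Theorem \ref{t1}. In any real analytic family, consider the parameters for which sinks accumulate on some $d$-dissipative horseshoe and some set of its generic tangencies. They form a set of Hausdorff dimension at most $1/2+\delta$.

{\em (B)} Let $h_{a,b}(x,y)=(x^2+a+y,\,bx)$, with $b\neq0$ fixed and small. The set of $a\in(-3,3)$ for which sinks accumulate on some horseshoe of $h_{a,b}$ and some set of its generic tangencies has Hausdorff dimension at most
$$\frac12+\frac{600}{\sqrt{|\log|b||}} .$$
\end{teo}

The hypothesis of part (A) is met near every dissipative quadratic tangency that is unfolded generically. Indeed, the rescaled return maps converge to the quadratic family (\cite{pt}, Chapter 3), so deep enough rescalings have only $d$-dissipative horseshoes in a given compact region.

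\vspace{.2cm}

Palis \cite{p} conjectured that finiteness of the number of attractors is typical. In the sense of generic families this fails for surface endomorphisms and in higher dimensions (\cite{b}, \cite{bb}). The question for surface diffeomorphisms is listed as open in \cite{bb}.

The known results in its favor, for almost every parameter, restrict the cyclicity. For cyclicity one and a linear horseshoe, Tedeschini-Lalli and Yorke \cite{ty} obtained measure zero and Wang \cite{w} obtained dimension at most $1/2$. Berger and De Simoi \cite{bds} extended that bound to H\'enon-like families. Gorodetski and Kaloshin \cite{gk} proved that a prevalent dissipative unfolding has finitely many localized sinks whose cyclicity is bounded, or small compared with the period. Their theorem allows short return times, so it neither contains Theorem \ref{t1} nor is contained in it.

Orbits of any cyclicity were treated by Palis and Yoccoz \cite{py} for horseshoes of dimension slightly larger than one, and by Takahasi \cite{t} for H\'enon-like maps. Both works describe a set of parameters of full density at a first bifurcation. Theorem \ref{t1} holds for almost every parameter inside the intervals of persistent tangencies.

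The constant $1/2$ cannot be lowered. For small $b$, Berger and De Simoi \cite{bds} constructed a set of parameters of dimension at least $1/2-C/|\log|b||$ with infinitely many sinks of cyclicity one near a fixed horseshoe. They suggested that more complex sinks might give a larger dimension. Theorem \ref{t2} shows that, in the limit $b\to0$, raising the cyclicity alone does not.

\vspace{.2cm}

To prove Theorem \ref{t1} we cut the orbit into long hyperbolic pieces. We glue two consecutive pieces whenever the angle between the incoming unstable direction and the outgoing stable direction is not too small for their expansions. Repeating this in rounds produces blocks of larger and larger expansion, so for a sink the process must stop. It can stop only at a block, of expansion about $T$, whose two end angles are at most about $1/T$. Such a block imposes one equation on the parameter, with precision about $T^{-2}$. There are only about $T$ of these equations, however many visits the block contains.

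The main steps are Lemma \ref{comp} and Propositions \ref{stop} and \ref{cover}. Several ingredients are borrowed. Cross forms go back to Shilnikov \cite{s}. Their composition through a fold, and the word {\em bicritical}, come from Palis and Yoccoz \cite{py}. The critical points of Section 5 are in the spirit of Benedicks and Carleson \cite{bc}. The subdivision in Section 6 is an analytic variant of Yomdin's \cite{y}.

We do not prove Palis' conjecture for dissipative surface diffeomorphisms. Our theorems need analyticity and strong dissipation, and they say nothing about a sequence of sinks whose shortest return times stay bounded. Some restriction is unavoidable in a statement about every family, since there are families along which infinitely many sinks persist (\cite{bmp}, \cite{mt}).

We end with two questions. Can sinks with bounded shortest return time be infinite in number for a set of positive measure in a typical dissipative family? Does $E$ have measure zero already for $d=1$?

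\section{Local coordinates.}

Until the end of Section 6 we assume the hypotheses of Theorem \ref{t1}. Put
$$\eps=\delta/4\le 1/40,\qquad \gamma=1-4\eps,\qquad \nu=1-10\eps,\qquad \eta=\eps/2,\qquad A=6/\eps,$$
so that $d=10^4\eps^{-2}$. The letter $C$ denotes constants that may depend on the family, $\Lambda$, $Q$ and $\eps$. They do not depend on the orbit, the parameter, or the scales $T_0$ and $T$ introduced below.

Cover $\Lambda\cup Q$ with finitely many real analytic charts $(x,y)$, independent of $t$. We choose them so that $E^s$ and $E^u$ on $\Lambda$, and the common tangent on $Q$, have slopes of modulus at most $1/10$. To each point near $\Lambda\cup Q$ we assign one chart, in which it lies at a definite distance from the boundary. The charts and the maps $f_t$ extend holomorphically to complex neighborhoods, also for complex $t$.

Orbits will be cut at certain points, called {\em joints}. Let $W$ be a segment of length $n$ of an orbit of $f_t$, from a joint $(x,y)$ to a joint $(x',y')$. A {\em cross form} of $W$ is a pair of holomorphic functions $\varphi,\psi$ on a polydisc with center $(x,x',t)$ such that
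$$f_\tau^n\big(\xi,\varphi(\xi,\xi',\tau)\big)=\big(\xi',\psi(\xi,\xi',\tau)\big).$$
It is understood that these complex segments depend holomorphically on $(\xi,\xi',\tau)$, are real for real arguments, give $W$ at the center, and pass through the chart of each inner joint of $W$. We write $\partial_1,\partial_2,\partial_3$ for the derivatives in $\xi,\xi',\tau$. Differentiating the identity gives $\partial_2\varphi\ne0$ and
\begin{equation}\label{det}
\partial x'/\partial y=1/\partial_2\varphi,\qquad |\det Df_\tau^n|=|\partial_1\psi|/|\partial_2\varphi| .
\end{equation}
Hence $W$ determines the germ of its cross form. The {\em size} of $W$ is the value $P=P_W$ of $1/|\partial_2\varphi|$ at the center.

\begin{defi}\label{block}\em
Let $r>0$ be the constant of Lemma \ref{pieces}. The segment $W$ is a {\em $K$-block} if it has a cross form on
$$\Delta_W=\{|\xi-x|<r,\ |\xi'-x'|<P^{-\nu},\ |\tau-t|<P^{-1-\nu}\}$$
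that satisfies there:

(B1) $|\partial_2\varphi|\le K/P$ and $|\partial_1\psi|\le P^{-d}$.

(B2) $|\partial_1\varphi|$, $|\partial_3\varphi|$, and the first and second derivatives of $\psi$ with respect to $(\xi',\tau)$, are bounded by $K$.

(B3) The abscissa $\xi_i$ of the complex segment at each inner joint satisfies $|\partial_1\xi_i|+|\partial_2\xi_i|\le1$ and $|\partial_3\xi_i|\le P$.

If a block $B$ is followed by a block $R$, the {\em angle} at their common joint is $e=\partial_1\varphi_R-\partial_2\psi_B$, with both derivatives taken at the centers.
\end{defi}

\begin{lema}\label{pieces}
There exist $U$, $m$ and positive constants $r,c_0,K_0$ such that, for every large $T_0$, there are $V$, $I$ and $n_0$ with the following property.

Every localized periodic orbit of $f_t$, $t\in I$, that visits $V$ is a bi-infinite concatenation of $K_0$-blocks without inner joints, with sizes in $[T_0,T_0^3]$ and lengths at most $n_0$. The joints are all the visits and some points of $U$. At a joint between blocks $B$ and $R$, with derivatives taken at the centers:

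(i) $|\partial_2\psi_B|\le1/8$ and $|\partial_1\varphi_R|\le 1/8$.

(ii) If the joint lies in $U$, then $|e|\ge2c_0$.

(iii) If the joint is a visit, then $|\partial_1^2\varphi_R-\partial_2^2\psi_B|\ge2c_0$ and $|\partial_3\varphi_R-\partial_3\psi_B|\ge2c_0$.
\end{lema}

{\em Proof:} Take $U$ with $\overline U\cap Q=\emptyset$, so small that for small $t$ it carries narrow invariant stable and unstable cones, and the inequality of Definition \ref{dis} persists for vectors in the unstable cones. Fix $m$ as in Definition \ref{loc}.

Consider a long segment $z_0,\dots,z_n$ contained in $U$, except possibly for its first or last $m$ points, in which case $z_0$ or $z_n$ is a visit. Along it there are two invariant line fields $s_i,u_i$, exponentially contracted and expanded, with uniform constants and angles. If $n$ is large and $V$, $I$ are small, then $s_0$ is close to the stable direction and $u_n$ is close to the unstable direction. So both are uniformly transverse to the vertical. If $\sigma$ is the expansion along $u_0$, then $|\det Df_t^n|\le C\sigma^{-d}$.

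Consider the linear problem $v_{i+1}=Df_t(z_i)v_i+w_i$, with the abscissas of $v_0$ and $v_n$ prescribed. Hyperbolicity gives a uniformly bounded particular solution. We adjust the two abscissas by adding solutions along $s_i$ and $u_i$, which is possible by the transversality above. Thus the problem has a unique solution, bounded in the supremum norm uniformly in $n$. The holomorphic implicit function theorem gives a cross form on a polydisc of uniform radius $2r$ in all three variables. Cauchy's estimates give (B2).

The same linear estimates hold along the complex segments. So their dependence on $\xi$ decays exponentially from the left end, and their dependence on $\xi'$ decays exponentially from the right end. Moreover, $|\partial_2\varphi|$ is comparable to the inverse of their expansion.

Since $n\le C\log\sigma$, for $|\tau-t|\le C/\sigma$ the sum of the distances between the complex segment and the real one is bounded. Hence their expansions are comparable, and so are their Jacobians. It follows that $P$ is comparable to $\sigma$ and that $|\partial_2\varphi|\le K_0/P$ on $\Delta_W$. By (\ref{det}), $|\partial_1\psi|\le CP^{-d-1}\le P^{-d}$. This is (B1), and (B3) is empty.

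Expansions are multiplicative up to a constant, and the return times are as long as we wish when $V$ and $I$ are small. So we can cut the orbit between consecutive visits into segments with sizes in $[T_0,T_0^3]$. Their lengths are at most $n_0=C\log T_0$.

The number $\partial_1\varphi_R$ is the slope of the preimage of the vertical, and $\partial_2\psi_B$ is the slope of the image of the vertical. They are close to the stable and unstable slopes respectively. This gives (i) and (ii).

For (iii), apply the implicit function theorem to the whole forward orbit of $q\in Q$. It gives the function $s(x,t)$ of Definition \ref{tan} on a uniform complex polydisc, depending continuously on $q$. Let $R$ be an initial segment of that orbit, of length $n$. Then $s(\xi,\tau)=\varphi_R(\xi,\xi'(\xi,\tau),\tau)$ for a bounded function $\xi'$. Hence $s-\varphi_R(\cdot,x',\cdot)$ is exponentially small in $n$ on a fixed polydisc, and so are its derivatives up to order two at the center. The same argument applies to $u$ and $\psi_B$.

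By compactness of $Q$, (iii) holds with room to spare for segments of the orbits of $Q$, for some $c_0>0$ and all large $T_0$. The lengths are bounded by $n_0$, so it also holds for all segments that start or end in $V$, if $V$ and $I$ are small. $\;\Box$

\vspace{.2cm}

We shall often use the following form of Cauchy's estimates. If a holomorphic function is bounded by $D$ on a polydisc, then on that polydisc shrunk by a factor $\theta\le1/2$ it differs from its central value by at most $C\theta D$.

\begin{lema}\label{forward}
There is $\theta_0>0$ with the following property. Let $W$ be a $2K_0$-block of size $P$, and suppose that
$$|\xi-x|\le\theta_0r,\qquad |\tau-t|\le\theta_0P^{-1-\nu},\qquad h:=|\upsilon-\varphi(\xi,x',\tau)|\le\theta_0P^{-1-\nu}.$$
Then $\varphi(\xi,\xi',\tau)=\upsilon$ for some $\xi'$ with $|\xi'-x'|\le2Ph$. This $\xi'$ depends holomorphically on $(\xi,\upsilon,\tau)$, and $1/2\le P|\partial_2\varphi|\le2$ at that point.

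In particular, for large $P$ the map $(z,\tau)\mapsto f_\tau^n(z)$ is given by the cross form on the complex ball of radius $P^{-2}$ about $(x,y,t)$, and it is $CP$-Lipschitz there.
\end{lema}

{\em Proof:} On $\Delta_W$ shrunk by $3\theta_0$, the function $\partial_2\varphi$ differs from its central value by at most $C\theta_0/P$. Rouch\'e's theorem gives the first claim. The second follows from (B1), (B2) and $\nu<1$. $\;\Box$

\section{Composition of blocks.}

\begin{lema}\label{comp}
Let $T$ be large and $K\le2K_0$. Let $B$ and $R$ be consecutive $K$-blocks with sizes in $[T,T^{2A}]$, and suppose that their angle satisfies $T^{-\gamma}/2\le|e|\le1/2$. Then their concatenation $W$ is a $(K+T^{-\eps/2})$-block of size
$$P=P_B\,|e|\,P_R\ \ge\ \tfrac12T^{4\eps}\max(P_B,P_R).$$
At the centers, the numbers $\partial_1\varphi$ and $\partial_1^2\varphi$ of $W$ differ from those of $B$ by at most $T^{-d/2}$, and $\partial_3\varphi$ differs by at most $T^{-\eps}$. The numbers $\partial_2\psi$, $\partial_2^2\psi$ and $\partial_3\psi$ of $W$ differ from those of $R$ by at most $T^{-d/2}$.
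\end{lema}

{\em Proof:} Define $P=P_B|e|P_R$. The stated lower bound is immediate. Let $x^*$ be the abscissa of the common joint, and let $\Delta^+$ be the polydisc $\Delta_W$ with its last two radii doubled. Put
$$\rho=P^{-\nu}/P_R,\qquad \ell=C_1\rho/|e|,$$
where $C_1$ is a constant chosen below. Note that $P^{-1-\nu}\le\rho$ and $T^{-d/2}\le T^{-6A}\le\rho$. Since $1+2\nu-\gamma(2+\nu)=2\eps-40\eps^2\ge\eps$, we have
\begin{equation}\label{ell}
\frac{\ell}{|e|}=\frac{C_1}{P_B^{\nu}P_R^{1+\nu}|e|^{2+\nu}}\le CT^{-\eps},\qquad
\ell\le\frac{C_1P_B^{-\nu}}{P_R|e|}\le CT^{-4\eps}P_B^{-\nu}.
\end{equation}
Let $(\xi,\xi',\tau)\in\Delta^+$ and $|w-x^*|\le\ell$. By (\ref{ell}) and the lower bound for $P$, the point $(w,\xi',\tau)$ lies in $\Delta_R$ shrunk by $CT^{-\eps}$. The point $(\xi,w,\tau)$ lies in $\Delta_B$ with its last two radii shrunk by $CT^{-\eps}$.

We must solve
$$F(w):=\varphi_R(w,\xi',\tau)-\psi_B(\xi,w,\tau)=0 .$$
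By (B1) and (B2), $|F(x^*)|\le C\rho$. We fix $C_1$ so that this gives $|F(x^*)|\le|e|\ell/4$.

Cauchy's estimates in the first variable bound $\partial_1^2\varphi_R$ and $\partial_1\partial_3\varphi_R$ by $C$, and $\partial_1\partial_2\varphi_R$ by $C/P_R$. In the second variable they bound $\partial_1\partial_2\psi_B$ by $CP_B^{\nu-d}\le\rho$. Together with (B2) and (\ref{ell}), this gives
$$|F'(w)-e|\le C(\ell+\rho)\le CT^{-\eps}|e| .$$
So $F$ has a unique zero $w=w(\xi,\xi',\tau)$ with $|w-x^*|<\ell$. It is holomorphic on $\Delta^+$ and real for real arguments. The cross form of $W$ is
$$\varphi=\varphi_B(\xi,w,\tau),\qquad \psi=\psi_R(w,\xi',\tau).$$
Implicit differentiation gives
$$\partial_1w=\frac{\partial_1\psi_B}{F'},\qquad \partial_2w=-\frac{\partial_2\varphi_R}{F'},\qquad \partial_3w=\frac{\partial_3\psi_B-\partial_3\varphi_R}{F'} .$$
Hence $|\partial_1w|\le2P_B^{-d}/|e|\le T^{1-d}$, $|\partial_2w|\le CT^{-4\eps}$ and $|\partial_3w|\le CT^{\gamma}$.

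We check (B1). We have $\partial_2\varphi=\partial_2\varphi_B\,\partial_2w$, whose modulus at the center is $1/P$. So $P$ is the size of $W$. On the shrunk polydisc $|\partial_2\varphi_R|\le(1+CT^{-\eps})/P_R$, and therefore $|\partial_2\varphi|\le K(1+CT^{-\eps})/P$. Also, since $|e|\le1/2$,
$$|\partial_1\psi|=|\partial_1\psi_R\,\partial_1w|\le2(P_BP_R)^{-d}/|e|\le P^{-d}.$$

We check (B2) and the comparisons at the centers. We have
$$\partial_1\varphi=\partial_1\varphi_B+O(T^{1-d}),\qquad \partial_3\varphi=\partial_3\varphi_B+O(T^{\gamma-1}).$$
The function $\varphi(\xi,x',t)-\varphi_B(\xi,x^*,t)$ is $O(T^{1-d})$ on $|\xi-x|<r$. So its first two derivatives at $x$ are smaller than $T^{-d/2}$.

The function $\psi-\psi_R(x^*,\xi',\tau)$ is $O(T^{-d})$ on $\Delta^+$. So its first and second derivatives in $(\xi',\tau)$ on $\Delta_W$ are at most $CT^{-d}P^4\le CT^{16A-d}\le T^{-d/2}$.

Finally, (B3) holds for the new inner joint, whose abscissa is $w$. It holds for the old ones by the chain rule, because $|\partial_1w|+|\partial_2w|\le1$ and $\max(P_B,P_R)+CT^\gamma\le P$. $\;\Box$

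\section{Bicritical blocks.}

Fix a large $T_0$, with the corresponding $V$, $I$ and $n_0$, and put $T_{k+1}=T_k^{1+\eta}$. Take a localized periodic orbit that visits $V$, regarded as a bi-infinite sequence. We construct coarser and coarser partitions ${\cal P}_0,{\cal P}_1,\dots$ of it into blocks. They need not be periodic. The blocks of ${\cal P}_k$ are said to have {\em order $k$}, and their sizes will lie in $[T_k,T_k^A]$. The partition ${\cal P}_0$ is that of Lemma \ref{pieces}.

\begin{defi}\em
A block of ${\cal P}_k$ is {\em short} if its size is less than $T_{k+1}$, and {\em long} otherwise. A joint between two blocks of ${\cal P}_k$ is {\em open} if its angle satisfies $|e|\ge T_k^{-\gamma}$. A short block is {\em bicritical} if neither of its ends is open.
\end{defi}

If ${\cal P}_k$ has a bicritical block, the construction stops. Otherwise we define ${\cal P}_{k+1}$ in two steps, using Lemma \ref{comp} with $T=T_k$.

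First choose a maximal family of disjoint pairs of adjacent short blocks separated by an open joint. Compose each pair.

Every remaining short block has an open end. By maximality, its neighbor across that end is a long block or one of the pairs. Choose one such neighbor and compose the short block with it. Each long block or pair receives at most two short blocks, which we attach one at a time.

The earlier compositions in the round change an angle by at most $CT_k^{-d/2}$. So each joint that we use still has $|e|\ge T_k^{-\gamma}/2$. Each resulting block is either an unchanged long block or has size at least $T_k^{1+4\eps}/2\ge T_{k+1}$. All sizes that occur are at most $T_k^{A}T_k^{2+2\eta}\le T_k^{A+3}=T_{k+1}^A$.

A block of order $k+1$ is a union of at most four blocks of order $k$, obtained by at most three compositions. The sum $\sum_kT_k^{-\eps/2}$ is as small as we wish when $T_0$ is large. So Lemma \ref{comp} shows by induction that its hypotheses remain valid, and that the following properties hold.

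\begin{description}
\item[(P1)] All blocks are $2K_0$-blocks and all angles have modulus at most $1/2$. A block of order $k$ has length at most $4^kn_0$.

\item[(P2)] At a joint in $U$ the angle has modulus at least $c_0$. At a visit, the two inequalities of Lemma \ref{pieces}(iii) hold with $c_0$ in place of $2c_0$, even if $B$ and $R$ have different orders.

\item[(P3)] Let $j\le k$. If blocks of orders $j$ and $k$ start at the same joint, their central values of $\partial_1\varphi$ differ by at most $4T_j^{-d/2}$. The same is true of $\partial_2\psi$ for blocks that end at the same joint.
\end{description}

\begin{prop}\label{stop}
If a localized periodic orbit is not a saddle, then it visits $V$ and the construction stops at some order $k$. In that case one of its return times is at most $4^kn_0$.
\end{prop}

{\em Proof:} A localized periodic orbit with no visits lies in $U$, so it is a saddle. Suppose that the orbit visits $V$. By (\ref{det}) and (B1), each block of ${\cal P}_0$ has Jacobian at most $T_0^{1-d}$ in the charts. So the product of the two multipliers has modulus less than one.

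If the orbit is not a saddle, its multipliers lie in the closed unit disc, and at most one lies on the circle. Then $\|Df_t^n\|$ is bounded along the orbit for $n\ge0$. By (\ref{det}) the sizes of its blocks are bounded. Since $T_k\to\infty$, the construction stops.

By (P2) both ends of a bicritical block are visits. By (P1) its length is at most $4^kn_0$. $\;\Box$

\vspace{.2cm}

Let $X_k$ be the set of $t\in I$ for which the construction stops at order $k$, for some localized periodic orbit of $f_t$ and some choices made in the rounds.

\begin{prop}\label{cover}
For large $k$, the set $X_k$ is covered by at most $T_k^{1+2\eps}$ intervals of length $T_k^{-2+9\eps}$.
\end{prop}

We prove this proposition in Section 6.

\section{Approximation by critical orbits.}

From now on $T_0$ is fixed, the constants $C$ may depend on it, and $k$ is large. Put
$$T=T_k,\qquad H=T^{\eps/100},\qquad L=\log T .$$
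Let $j$ be the largest integer such that $T_j^A\le H$. Then $T_j\ge H^{1/(2A)}=T^{\eps^2/1200}$, so
\begin{equation}\label{tiny}
T_j^{-d/2}\le T^{-4},\qquad k-j\le C .
\end{equation}
Blocks of order $j$ have size at most $H$ and length at most $4^jn_0\le L^C$.

A {\em critical joint} is an end of a bicritical block of order $k$, for any orbit and any parameter. It comes with the two blocks $B$, $R$ of order $j$ that meet there. By (P3) and (\ref{tiny}), their angle has modulus at most $2T^{-\gamma}$.

The next lemma is where the strong dissipation pays off. It says that very few curves are needed to describe all critical joints.

\begin{lema}\label{crit}
There is a family $\cal C$ of at most $H^{31}$ triples $(t_c,\kappa,\chi)$, each attached to a chart, with the following properties.

The number $t_c$ is real. The function $\kappa(\tau)$ is holomorphic on $|\tau-t_c|<H^{-6}$, with $|\kappa'|\le CH$. The function $\chi(\xi,\tau)$ is holomorphic on the $H^{-3}$-neighborhood of the graph of $\kappa$, and it is bounded by $C$ together with its first and second derivatives. Both functions are real for real arguments.

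For every critical joint $(x,y)$, with parameter $t$ and left block $B$, there is a triple in the same chart such that
$$|t-t_c|\le H^{-10},\qquad |\kappa(t)-x|\le CHT^{-\gamma},$$
and such that $\chi$, $\partial_\xi\chi$, $\partial_\tau\chi$ at $(x,t)$ differ by at most $T^{-3}$ from the central values of $\psi_B$, $\partial_2\psi_B$, $\partial_3\psi_B$.
\end{lema}

{\em Proof:} Classify the critical joints by the lengths of $B$ and $R$, the three charts at their ends, and the cell of a grid of mesh $H^{-10}$ that contains the initial point of $B$ and the parameter. There are at most $L^CH^{30}\le H^{31}$ classes.

Choose a representative $(B_c,R_c,t_c)$ of each class, and let $\bar x$ be the initial abscissa of $B_c$. Put $\chi(\xi,\tau)=\psi_{B_c}(\bar x,\xi,\tau)$. For $z=(\xi,\xi')$ define
$$G(z,\tau)=\big(\varphi_{R_c}(\xi,\xi',\tau)-\chi(\xi,\tau),\ \ \partial_1\varphi_{R_c}(\xi,\xi',\tau)-\partial_\xi\chi(\xi,\tau)\big).$$
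This map is defined on a polydisc of radii at least $H^{-2}$ about the center $(z_c,t_c)$ of $\Delta_{R_c}$. Its first derivatives are bounded by $C$ there, so its second derivatives are bounded by $CH^2$ on the half polydisc. At the center, $|G|\le2T^{-\gamma}$ and
$$D_zG=\begin{pmatrix} e&\partial_2\varphi_{R_c}\\ \beta&O(1/P_{R_c})\end{pmatrix},\qquad |e|\le2T^{-\gamma},\quad|\beta|\ge c_0,$$
by (P2). Hence $\|(D_zG)^{-1}\|\le CP_{R_c}\le CH$.

For $|z-z_c|\le H^{-4}$ and $|\tau-t_c|<H^{-6}$, the matrix $D_zG$ varies by at most $CH^{-2}$, and $|G(z_c,\tau)|\le CH^{-6}$. The contraction principle gives a unique zero $z(\tau)$ of $G$ in that ball. It is holomorphic and real for real $\tau$. It satisfies $|z'|\le CH$ and
\begin{equation}\label{newton}
|z(\tau)-z|\le CH\,|G(z,\tau)|\qquad\mbox{whenever } |z-z_c|\le H^{-4}.
\end{equation}
Let $\kappa$ be the first coordinate of $z(\tau)$.

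Let $(B,R,t)$ be any critical joint in the class. By Lemma \ref{forward}, applied twice, $B$ and $R$ are among the segments described by the cross forms of $B_c$ and $R_c$. Their ends lie within $CH^{-8}$ of those of $B_c$ and $R_c$. In particular, the corresponding cross forms have the same germs.

By (B1), changing the first argument of $\psi_{B_c}$ changes that function by at most $CT_j^{-d}$. By Cauchy's estimates it changes the derivatives $\partial_2,\partial_3$ by at most $CH^2T_j^{-d}\le T^{-3}$. This proves the assertion on $\chi$.

It follows that $|G|\le3T^{-\gamma}$ at the center of $\Delta_R$. Then (\ref{newton}) gives the assertion on $\kappa$. $\;\Box$

\vspace{.2cm}

Let $W$ be a bicritical block of order $k$ at the parameter $t$, going from $(x,y)$ to $(x',y')$. Its size satisfies $T\le P<T^{1+\eta}$. Let $(t_c,\kappa,\chi)$ and $(t_c^+,\kappa^+,\chi^+)$ be the triples of its two ends.

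The block $W$ is a union of $l\le4^{k-j}\le C$ blocks of order $j$. Let $0=m_0<m_1<\dots<m_l$ be the times of their ends. Using the charts of those joints, define
$$\zeta_i(\tau)=f_\tau^{m_i}\big(\kappa(\tau),\chi(\kappa(\tau),\tau)\big),\qquad g(\tau)=\big(\mbox{abscissa of }\zeta_l(\tau)\big)-\kappa^+(\tau).$$

\begin{lema}\label{orbit}
For $0\le i\le l$, the point $\zeta_i(t)$ lies within $CT^{-3/4}$ of the point of $W$ at time $m_i$, and $|\zeta_i'(t)|\le CT^{1+\eta}$. Moreover,
$$|g(t)|\le CH^2T^{1+\eta-2\gamma},\qquad |g'(t)|\ge T/C .$$
\end{lema}

{\em Proof:} Let $\varphi=\varphi_W$ and $\xi=\kappa(t)$, so that $|\xi-x|\le CHT^{-\gamma}$. Compare the functions $\chi(\cdot,t)$ and $\varphi(\cdot,x',t)$. At $x$ their values differ by at most $T^{-3}$. Their slopes differ by at most $3T^{-\gamma}$, by Lemma \ref{crit} and (P3), because the joint is not open. Their second derivatives are bounded. Hence
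$$h:=|\chi(\xi,t)-\varphi(\xi,x',t)|\le CH^2T^{-2\gamma}.$$
We have $(1+\nu)(1+\eta)\le2-9\eps=2\gamma-\eps$. Therefore $h\le T^{-\eps/2}P^{-1-\nu}$.

By Lemma \ref{forward}, the orbit of $\zeta_0(t)$ is described by the cross form of $W$, with a final abscissa $\xi'$ such that
$$|\xi'-x'|\le2Ph\le2T^{-\eps/2}P^{-\nu}.$$
By (B3), the abscissas at the inner joints move by at most $P^{-\nu}\le T^{-3/4}$. The ordinates are given by the functions $\psi$ of the blocks of order $j$, whose first derivatives are bounded. This proves the first assertion. Also
$$|g(t)|\le2Ph+|x'-\kappa^+(t)|\le CPH^2T^{-2\gamma},$$
because $PT^{-\gamma}\ge1$.

Now differentiate the identity $\chi(\kappa(\tau),\tau)=\varphi(\kappa(\tau),\xi'(\tau),\tau)$ at $\tau=t$:
$$\partial_2\varphi\,\frac{d\xi'}{d\tau}=(\partial_\tau\chi-\partial_3\varphi)+(\partial_\xi\chi-\partial_1\varphi)\,\kappa' .$$
The point $(\xi,\xi',t)$ lies in $\Delta_W$ shrunk by $2T^{-\eps/2}$. So, by (P2) and Lemma \ref{crit}, the first bracket has modulus between $c_0/2$ and $C$. The second bracket is $O(HT^{-\gamma})$, and $|\kappa'|\le CH$.

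Thus $|d\xi'/d\tau|$ is comparable to $P$. Since $|(\kappa^+)'|\le CH$, we get $|g'(t)|\ge T/C$. By (B3), the abscissas at all the joints have derivatives $O(P)$, and so do the ordinates. $\;\Box$

\section{Proof of Proposition \ref{cover}.}

For a real interval $J$, let $\widehat J$ be the complex disc with the same center and radius $2|J|$. If $J'\subset J$, then $\widehat{J'}\subset\widehat J$.

\begin{lema}\label{yom}
(a) Let $\zeta:\widehat J\to\mathbb C^2$ be holomorphic and bounded by $C$, and let $\Theta>0$. Then the set $\{t\in J:|\zeta'(t)|\le\Theta\}$ is covered by at most $L^C(1+\Theta H^3|J|)$ subintervals $J'$ with disjoint interiors, such that each $\zeta(\widehat{J'})$ has diameter at most $H^{-3}$.

(b) Let $g:\widehat J\to\mathbb C$ be holomorphic, bounded by $C$ and real on $J$, and let $\alpha\ge T^{-2}$. Then the set $\{t\in J:|g(t)|\le\alpha,\ |g'(t)|\ge T/C\}$ is covered by at most $CL$ intervals of length $C\alpha/T$.
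\end{lema}

{\em Proof:} (a) Rescale so that $|J|=1$. This replaces $\Theta$ with $\Theta_1=\Theta|J|$. On the concentric disc of radius $1$, the derivative $\zeta'$ is bounded by $C$ and lies within $T^{-10}$ of a Taylor polynomial $\pi$ of degree at most $D=CL$. Let $Z$ be the set of real parts of the zeros of the components of $\pi$, ignoring any component that vanishes identically.

Partition $J$ into at most $CD^2L$ intervals $J'$, of length at most $1/4$, each of one of two kinds:
$$|J'|\le1/T\qquad\mbox{or}\qquad |J'|\le \mbox{dist}(J',Z)/(100D).$$
To do so, use lengths at most $1/T$ within distance $200D/T$ of $Z$, and lengths in geometric progression of ratio $1+1/(200D)$ farther away.

For an interval of the first kind, $\zeta(\widehat{J'})$ has diameter at most $C/T\le H^{-3}$.

For an interval of the second kind, factor the components of $\pi$. Each of them has modulus on $\widehat{J'}$ at most twice its modulus at any point of $J'$. So, if $J'$ meets the given set, then $|\zeta'|\le C(\Theta_1+T^{-10})$ on $\widehat{J'}$. Cut $J'$ into at most $1+C\Theta_1H^3|J'|$ equal parts that satisfy the required bound. Summing over $J'$ proves (a).

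(b) If $|J|\le T^{-3}$, one interval suffices. Otherwise there is a real polynomial $\pi$ of degree at most $CL$ such that $|g-\pi|\le T^{-10}$ and $|g'-\pi'|\le1$ on $J$. The set $\{|\pi|\le2\alpha,\ |\pi'|\ge T/(2C)\}$ has at most $CL$ components. On each of them $\pi$ is monotone, so each has length at most $C\alpha/T$. $\;\Box$

\vspace{.2cm}

{\em Proof of Proposition \ref{cover}:} To each bicritical block of order $k$ we have associated two triples of $\cal C$, the times $m_1,\dots,m_l$ and the charts at those times. Since $l\le C$ and $m_{i+1}-m_i\le L^C$, these data take at most $H^{62}L^C$ values.

Fix the data. They determine the functions $\zeta_i$ and $g$. Let $X\subset X_k$ be the set of parameters that have a bicritical block with these data, and assume that it is not empty. Then $X$ lies in $J_0=[t_c-H^{-10},t_c+H^{-10}]$, and $\zeta_0$ and $\kappa^+$ are holomorphic and bounded on $\widehat{J_0}$.

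We construct families ${\cal J}_i$, $0\le i\le l$, of subintervals of $J_0$ with disjoint interiors. Each family covers $X$, and $\zeta_i$ is holomorphic and bounded by $C$ on $\widehat J$ for every $J\in{\cal J}_i$. We start with ${\cal J}_0=\{J_0\}$.

Given $J\in{\cal J}_i$, apply Lemma \ref{yom}(a) to $\zeta_i$ with $\Theta=CT^{1+\eta}$. By Lemma \ref{orbit}, the resulting intervals $J'$ cover $X\cap J$. Keep those that meet $X$.

Take $t\in J'\cap X$. The point $\zeta_i(t)$ lies within $CT^{-3/4}$ of the initial point of a block of order $j$ for $f_t$. This block has length $m_{i+1}-m_i$ and size at most $H$. For $\tau\in\widehat{J'}$, the point $(\zeta_i(\tau),\tau)$ therefore lies in the ball of Lemma \ref{forward} for that block. So $\zeta_{i+1}$ is holomorphic and bounded on $\widehat{J'}$.

These intervals $J'$ form ${\cal J}_{i+1}$. The intervals of ${\cal J}_i$ have total length at most $1$, so
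$$\#{\cal J}_{i+1}\le L^C\big(\#{\cal J}_i+T^{1+\eta}H^3\big).$$
Since $l\le C$, we obtain $\#{\cal J}_l\le L^CT^{1+\eta}H^3$.

On each $J\in{\cal J}_l$, apply Lemma \ref{yom}(b) to $g$ with $\alpha=CH^2T^{1+\eta-2\gamma}$. By Lemma \ref{orbit}, the set $X\cap J$ is covered by at most $CL$ intervals of length
$$CH^2T^{\eta-2\gamma}\le T^{-2+9\eps}.$$
Summing over all the data, the number of intervals is at most $L^CH^{65}T^{1+\eta}\le T^{1+2\eps}$. $\;\Box$

\section{Conclusion of the main results.}

{\em Proof of Theorem \ref{t1}:} By Proposition \ref{stop},
$$E_N\subset\bigcup_{k\,:\,4^kn_0\ge N}X_k .$$
Since $\delta=4\eps$ and $\eps\le1/40$, we have
$$(2-9\eps)(1/2+\delta)=1+\tfrac72\eps-36\eps^2\ge1+\tfrac52\eps .$$
By Proposition \ref{cover}, for large $k$ the set $X_k$ has a cover with $\sum|J|^{1/2+\delta}\le T_k^{-\eps/2}$. These numbers are summable in $k$, which proves (a).

It follows that $E$ has zero Hausdorff measure in dimension $1/2+\delta<1$. This gives (b). $\;\Box$

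\vspace{.3cm}

{\em Proof of part (A) of Theorem \ref{t2}:} Fix a countable base of $M$. Consider quadruples $(U,V,m,I)$ in which $U$ and $V$ are finite unions of basic sets and $I$ has rational ends. Each quadruple defines a set $E$ as in Theorem \ref{t1}. Let $E^*$ be the union of those sets $E$ that have dimension at most $1/2+\delta$. This is a countable union, so $E^*$ has dimension at most $1/2+\delta$.

Suppose that, at a parameter $t$, sinks accumulate on $(\Lambda,Q)$, with $\Lambda$ $d$-dissipative. Apply Theorem \ref{t1} with the origin at $t$. We may take $V$ and $I$ so small that $f_\tau^i(\overline V)\cap\overline V=\emptyset$ for $0<i\le m$ and $\tau\in I$.

Now shrink $U$, $V$ and $I$ to obtain one of the countably many quadruples. We do this keeping $t\in I$, $Q\subset V$ and $\Lambda\cup\bigcup_{|i|\ge m}f_t^i(Q)\subset U$. An orbit that is localized for the smaller sets is localized for the original ones, with the same visits. So the new set $E$ is contained in the old one, and hence $E\subset E^*$.

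The compact set $\Gamma=\Lambda\cup\bigcup_if_t^i(Q)$ meets $\overline V$ only in $Q$. Given $N$, a periodic orbit contained in a small enough neighborhood of $\Gamma$ is localized. Its visits are close to $Q$, so its return times are at least $N$. By assumption some such orbit is a sink. Hence $t\in E_N$ for every $N$, and $t\in E^*$. $\;\Box$

\vspace{.3cm}

{\em Proof of part (B) of Theorem \ref{t2}:} Let $|a|\le3$ and $0<|b|\le1$. A bounded orbit satisfies $x_{n+1}=x_n^2+a+bx_{n-1}$. So $\omega=\sup|x_n|$ satisfies $\omega^2\le2\omega+3$, and $\omega\le3$.

Therefore $\|Dh_{a,b}\|<7$ on every horseshoe. Every horseshoe is then $d$-dissipative for $d=|\log|b||/\log7$. For small $b$ we can apply part (A) with
$$\delta=400/\sqrt d\le600/\sqrt{|\log|b||}.\qquad\Box$$

\begin{thebibliography}{XXXXX 2222}

\bibitem[B 2016]{b} P. Berger. {\em Generic family with robustly infinitely many sinks.} Invent. Math. {\bf 205} (2016), pp 121--172.

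\bibitem[BB 2026]{bb} P. Berger and S. Biebler. {\em $C^\infty$-Kolmogorov typicality of maps exhibiting infinitely many sinks.} arXiv:2612.43810.

\bibitem[BC 1991]{bc} M. Benedicks and L. Carleson. {\em The dynamics of the H\'enon map.} Ann. of Math. {\bf 133} (1991), pp 73--169.

\bibitem[BDS 2016]{bds} P. Berger and J. De Simoi. {\em On the Hausdorff dimension of Newhouse phenomena.} Ann. Henri Poincar\'e {\bf 17} (2016), pp 227--249.

\bibitem[BMP 2018]{bmp} M. Benedicks, M. Martens and L. Palmisano. {\em Newhouse laminations.} arXiv:1811.00617.

\bibitem[CCE 2008]{cce} E. Catsigeras, M. Cerminara and H. Enrich. {\em Simultaneous continuation of infinitely many sinks near a quadratic homoclinic tangency.} arXiv:0812.0610.

\bibitem[GK 2007]{gk} A. Gorodetski and V. Kaloshin. {\em How often surface diffeomorphisms have infinitely many sinks and hyperbolicity of periodic points near a homoclinic tangency.} Adv. Math. {\bf 208} (2007), pp 710--797.

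\bibitem[MT 2026]{mt} D. Mints and D. Turaev. {\em High order tangencies, paratangencies, and universal dynamics.} arXiv:2611.29561.

\bibitem[N 1974]{n74} S. Newhouse. {\em Diffeomorphisms with infinitely many sinks.} Topology {\bf 13} (1974), pp 9--18.

\bibitem[N 1979]{n79} S. Newhouse. {\em The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms.} Publ. Math. IH\'ES {\bf 50} (1979), pp 101--151.

\bibitem[P 2000]{p} J. Palis. {\em A global view of dynamics and a conjecture on the denseness of finitude of attractors.} Ast\'erisque {\bf 261} (2000), pp 335--347.

\bibitem[PT 1993]{pt} J. Palis and F. Takens. {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations.} Cambridge University Press (1993).

\bibitem[PY 2009]{py} J. Palis and J.-C. Yoccoz. {\em Non-uniformly hyperbolic horseshoes arising from bifurcations of Poincar\'e heteroclinic cycles.} Publ. Math. IH\'ES {\bf 110} (2009), pp 1--217.

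\bibitem[R 1983]{r} C. Robinson. {\em Bifurcation to infinitely many sinks.} Comm. Math. Phys. {\bf 90} (1983), pp 433--459.

\bibitem[S 1967]{s} L. P. Shilnikov. {\em On a Poincar\'e--Birkhoff problem.} Math. USSR Sbornik {\bf 3} (1967), pp 353--371.

\bibitem[T 2012]{t} H. Takahasi. {\em Prevalent dynamics at the first bifurcation of H\'enon-like families.} Comm. Math. Phys. {\bf 312} (2012), pp 37--85.

\bibitem[TY 1986]{ty} L. Tedeschini-Lalli and J. A. Yorke. {\em How often do simple dynamical processes have infinitely many coexisting sinks?} Comm. Math. Phys. {\bf 106} (1986), pp 635--657.

\bibitem[W 1990]{w} X.-J. Wang. {\em The Newhouse set has a positive Hausdorff dimension.} Comm. Math. Phys. {\bf 131} (1990), pp 317--332.

\bibitem[Y 1987]{y} Y. Yomdin. {\em Volume growth and entropy.} Israel J. Math. {\bf 57} (1987), pp 285--300.

\end{thebibliography}
\end{document}
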